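\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\TVD}{\mathsf{TVD}}
\newcommand{\QIC}{\mathsf{QIC}}
\newcommand{\Gap}{\mathsf{Gap}L_\infty}
\newcommand{\mmc}{\mathrm{mmc}}
\newcommand{\rnd}[1]{\lfloor #1\rceil}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\poly}{poly}

\title{Lifting Linear Sketches to Quantum Streams:\\ Near-Optimal Pass--Space Tradeoffs for Frequency Moments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
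\maketitle

\begin{abstract}
We show that for every $p>2$, a quantum algorithm that approximates the frequency moment $F_p$ in $P$ passes over a turnstile stream needs $\Omega(n^{1-2/p}/(P^2\log^2 n))$ qubits. Hence the algorithm of Hamoudi and Magniez (ICALP, 2019) is optimal up to polylogarithmic factors. To our knowledge, no polynomial lower bound was known even for $F_3$ and two passes.

The bound comes from a lifting theorem in the spirit of Gribelyuk, Lin, Woodruff, Yu, and Zhou (STOC, 2025): any signal that a $P$-pass, $S$-qubit algorithm detects in Gaussian noise is also visible to a classical, non-adaptive, real-valued linear sketch with $O(P^2S\log^2 n)$ rows. As a consequence, with polylogarithmically many passes, quantum memory saves at most a polylogarithmic factor for every symmetric norm. We also determine the bounded-round quantum communication complexity of the gap $L_\infty$ problem up to polylogarithmic factors. The main new step shows that discrete Gaussian noise keeps the acceptance probability of a protocol bounded when the rate at which signals are planted is made complex.
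\end{abstract}

\section{Introduction}
A streaming algorithm reads a long sequence of updates to a vector $x\in\Z^n$ and must answer a question about $x$ with far too little memory to store it. In the \emph{turnstile} model, updates can both increase and decrease coordinates. The benchmark problem, going back to \cite{AMS99}, is to approximate the frequency moment $F_p=\sum_i|x_i|^p$. Its classical complexity for $p>2$ is well understood: $\widetilde O(n^{1-2/p})$ bits suffice in one pass \cite{IW05}, and $P$ passes require $\Omega(n^{1-2/p}/P)$ bits \cite{BJKS04}.

Quantum memory can be much more powerful than classical memory on a classical stream. Exponential savings are known for specially designed problems \cite{LeG09} and for maximum directed cut \cite{KPV24}, and more recently for entropy estimation with multiple passes \cite{FXL26} and in random-order streams \cite{Vor26}. For frequency moments, Montanaro \cite{Mon16} showed that quantum algorithms make better use of extra passes. Hamoudi and Magniez \cite{HM19} then approximated $F_p$, for integers $p\ge3$, with $\widetilde O(P)$ passes over a turnstile stream and only $\widetilde O(1+n^{1-2/p}/P^2)$ qubits.

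The known lower bounds are far from this. The strongest that we are aware of follow from Jain, Radhakrishnan, and Sen \cite{JRS03}. Their bound for the two-party $L_\infty$ problem gives the right exponent for one pass, but loses another power of the gap with each additional message. Their bound for multiparty disjointness, $\Omega(n/k^2)$ qubits for $k$ messages, gives at best $\Omega(n^{1-3/p}/P^3)$ qubits. These results leave room for a two-pass algorithm for $F_3$ with polylogarithmic memory. Braverman, Garg, Ko, Mao, and Touchette \cite{BGKMT18} found the right dependence on the number of rounds for two-party disjointness. This handles $F_\infty$, but says nothing about constant-factor approximation of $F_p$ for fixed $p$. The following question has thus remained open:
\begin{quote}
{\it How many qubits are needed to approximate $F_p$ in $P$ passes? Is the tradeoff of Hamoudi and Magniez optimal?}
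\end{quote}

For real-valued linear sketches, the exponent $1-2/p$ has a very short explanation. Let $g\sim\calN(0,I_n)$ and $\theta=te_i$, where $i$ is random and $t$ is a large multiple of $n^{1/p}$. Then $g$ and $g+\theta$ have very different $p$-norms. An orthogonal projection $\Pi$ of rank $k$ satisfies $\E\|\Pi\theta\|_2^2=kt^2/n$, so $\Pi g$ and $\Pi(g+\theta)$ have nearly the same law unless $k=\Omega(n^{1-2/p})$.

Gribelyuk, Lin, Woodruff, Yu, and Zhou \cite{GLWYZ25} showed how to lift such Gaussian arguments to integer sketches. Their idea is that sufficiently wide discrete Gaussian noise erases the arithmetic structure of a sketch, so that a discrete input can stand in for a continuous one. Jiang, Liu, and Yu \cite{JLY26} carried the resulting bounds over to all classical one-pass turnstile algorithms on streams of polynomial length. This suggests a route to the first question:
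\begin{quote}
{\it Can Gaussian lower bounds for real-valued linear sketches be lifted to quantum algorithms that make many passes?}
\end{quote}

\subsection{Our Contributions: Quantum Lifting and Applications}
We answer both questions, in the following model.

\begin{definition}[Quantum turnstile algorithm]
A stream is a sequence of updates $x_i\leftarrow x_i+\Delta$ with $\Delta\in\{-1,0,1\}$, starting from $x=0$. A $P$-pass algorithm with $S\ge1$ qubits reads the stream $P$ times. On each update it applies an arbitrary quantum channel to its memory. The channel may depend on the update, its position, the pass, and a read-only random string that is not charged to the space. A final measurement gives the output, which must be correct with probability at least $2/3$ on every stream of the permitted length.
\end{definition}

\begin{theorem}[Informal, see Theorem~\ref{thm:lifting}]\label{thm:informal}
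Let $g$ be a sufficiently wide Gaussian vector in $\R^n$, and let $\Theta$ be a set of polynomially bounded signals. Suppose a promise problem answers $0$ on most roundings of $g$, and $1$ on most roundings of $g\pm\theta$ for each $\theta\in\Theta$. If the problem has a $P$-pass algorithm with $S$ qubits, then there is a random real matrix $A$ with $O(P^2S\log^2n)$ rows such that for each $\theta\in\Theta$, with probability at least $0.9$,
\[\TVD\big(Ag,\,A(g+\theta)\big)\ge1/3.\]
\end{theorem}

Thus a lower bound for real-valued sketches lifts to quantum streams whenever it holds against a decoder that is told $\theta$. An \emph{$\alpha$-approximation} to a norm is a number between $\|x\|$ and $\alpha\|x\|$. We obtain the following bounds.

\begin{theorem}\label{thm:apps}
On turnstile streams of length $\poly(n)$, a $P$-pass quantum algorithm that outputs an $\alpha$-approximation to a norm on $\R^n$ needs $\Omega\big(\Lambda/(\alpha^2P^2\log^2n)\big)$ qubits, where $\Lambda$ is as follows.
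\begin{enumerate}
\item ($L_p$ norms) For fixed $p>2$, $\Lambda=n^{1-2/p}$.
\item (Symmetric norms) For a norm invariant under permutations and sign changes, $\Lambda=\mmc^2$, where $\mmc$ is the maximum modulus of concentration of \cite{BBCKY17}.
\item (Cascaded norms) For the $L_p$ norm of the $L_q$ norms of the rows of an $a\times b$ matrix, with $n=ab$ and fixed $p,q\ge2$, $\Lambda=a^{1-2/p}b^{1-2/q}$.
\item (General norms) For any norm within a factor $\poly(n)$ of the Euclidean norm, $\Lambda$ is the square of its Gaussian cotype-$2$ constant.
\end{enumerate}
\end{theorem}

The quantities in items 2 and 4 are defined in Section~\ref{sec:apps}. For constant $\alpha$, item 1 matches \cite{HM19} in both $n$ and $P$, up to polylogarithmic factors. Items 2 and 3 match the classical one-pass algorithms of \cite{BBCKY17} and \cite{AKO11} up to polylogarithmic factors whenever $P$ is polylogarithmic. Table~\ref{tab:results} gives a summary.

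\begin{table}[ht]
\centering
\small
\begin{tabular}{l|c|c|c}
& Upper bound & Previous quantum LB & Our quantum LB\\\hline
$F_3$, constant $P\ge2$ & $\widetilde O(n^{1/3})$ \cite{IW05} & none polynomial & $\widetilde\Omega(n^{1/3})$\\
$F_p$, $P\ge2$ & $\widetilde O(n^{1-2/p}/P^2)$ \cite{HM19} & $\Omega(n^{1-3/p}/P^3)$ \cite{JRS03} & $\widetilde\Omega(n^{1-2/p}/P^2)$\\
Symmetric norms & $\widetilde O(\mmc^2)$ \cite{BBCKY17} & --- & $\widetilde\Omega(\mmc^2/P^2)$
\end{tabular}
\caption{Space for constant-factor approximation in $P$ passes over a turnstile stream.}
\label{tab:results}
\end{table}

The results have two limits. First, our hard streams use deletions, and the insertion-only case remains open. Second, sketching bounds that rely on hiding $\theta$ from the decoder are not lifted. This is unavoidable with many passes: the $\Omega(d^2)$ bound for the operator norm of a $d\times d$ matrix in \cite{GLWYZ25} is beaten by the classical power method with $O(\log d)$ passes.

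\subsection{Our Contributions: Bounded-Round Quantum Communication}
In the problem $\Gap(n,t)$, for integers $n,t\ge2$, Alice and Bob hold $x,y\in\{0,\dots,2t\}^n$ and must distinguish $\|x-y\|_\infty\le1$ from $\|x-y\|_\infty\ge t$. Classically it needs $\Omega(n/t^2)$ bits \cite{BJKS04}, and it is a standard source of streaming and sketching lower bounds. The quantum bound of \cite{JRS03} for $r$ messages has the form $n/(\poly(r)\,t^{\Theta(r)})$. We remove the exponential loss.

\begin{theorem}\label{thm:gap}
Every quantum protocol for $\Gap(n,t)$ with $r$ messages and error at most $1/3$ communicates $\Omega\big(n/(rt^2\log^2(rt))\big)$ qubits, even with prior entanglement. Conversely, for $t\le n$, there is a protocol with $O(r)$ messages and $O\big((r+n/(rt^2))\log^2n\big)$ qubits.
\end{theorem}

We also show that the exponent $1-3/p$ is a real barrier for the usual reduction from multiparty disjointness. That problem has a one-way quantum protocol for $t$ players whose messages have $\widetilde O(1+n/t^3)$ qubits (Proposition~\ref{prop:disj}).

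\subsection{Technical Overview}
The argument of \cite{GLWYZ25} works with the kernel lattice of a sketch, and that of \cite{JLY26} finds a sketch by conditioning on the sequence of memory states. A quantum algorithm has neither a kernel nor a sequence of states on which to condition. We therefore smooth its acceptance probability, and recover a sketch only at the end, by duality.

\paragraph{Smoothing and complex planting rates.}
Give Alice a random vector $x$ and Bob the vector $x+z$. Each coordinate of $z$ is noise of unit width, to which a signal $\pm t$ is added with probability $w$. For Gaussian noise, the Fourier transform of one coordinate is
\[e^{-\omega^2/2}\big(1-w(1-\cos t\omega)\big).\]
This has modulus at most $1$ for every \emph{complex} $w$ with $|w|\le1/t^2$, because the noise damps each frequency at least as much as the signal can amplify it. By Poisson summation, a wide discrete Gaussian behaves in the same way. It follows that the acceptance probability $F(w)$ of a protocol with $K$ qubits is at most $4^K$ in modulus on this disc. It is also at most $1$ on $[0,1]$. Interpolating between the two bounds gives $|F(w)|\le\exp(O(Kt\sqrt{|w|}))$.

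If a protocol on $N$ coordinates finds and verifies $wN/2$ signals, then $F$ has a zero of that order at the origin. The growth bound then forces a cost of $\Omega(\sqrt w/t)$ qubits per coordinate. Studying the acceptance probability as a polynomial follows Razborov \cite{Raz03}, and using verification to create zeros follows \cite{Aar05,KSW07}. The bound on the disc is what produces the correct power of $t$.

\paragraph{Bringing in the rounds.}
Here we follow the scheme that \cite{BGKMT18} used for disjointness, based on Touchette's quantum information cost \cite{Tou15}. A protocol that detects one signal among $m$ coordinates, with $C$ qubits and $r$ messages, gives a protocol for a single coordinate with information cost $C/m$ on pure noise. Planting signals at rate $w$ adds $\widetilde O(rw)$ to this cost. Many independent copies can be compressed to their information cost, so
\[\sqrt w/t\le\widetilde O(C/m+rw).\]
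Taking $w$ slightly below $1/(rt)^2$ gives $C=\widetilde\Omega(m/(rt^2))$.

\paragraph{From coordinates to arbitrary signals.}
By the minimax theorem, either a quadratic form of small trace is large on every signal, or some distribution on signals has small covariance. In the first case we build a linear sketch from the form. In the second case, the Gaussian $g$ splits into many independent one-dimensional pieces, each parallel to a signal, plus a remainder. The pieces act as the $m$ coordinates above. They have to be discrete, and as in \cite{GLWYZ25} we use lattice smoothing to show that discrete pieces still simulate the continuous Gaussian.

\section{Preliminaries}
Logarithms are in base $2$, and $H_2$ is the binary entropy function. We write $|v|$ for the Euclidean norm and $|v|_\Sigma=|\Sigma^{-1/2}v|$. Rounding is coordinatewise, $\rnd{v}=\lfloor v+\frac12\rfloor$, so it commutes with integer translations. Total variation distance is denoted by $\TVD$.

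\subsection{Continuous and Discrete Gaussians}
Let $\varphi_\Sigma$ be the density of $\calN(0,\Sigma)$, and let $\Phi$ be the standard normal distribution function.

\begin{fact}\label{fact:shift}
For $g\sim\calN(0,\Sigma)$ we have $\TVD(g,g+v)=2\Phi(|v|_\Sigma/2)-1\le|v|_\Sigma/2$. When $|v|_\Sigma=1$, this lies between $0.38$ and $0.39$.
\end{fact}

The discrete Gaussian $\calD_s$ gives $z\in\Z$ probability proportional to $e^{-z^2/2s^2}$. For large $s$ it satisfies
\begin{equation}\label{eq:dg}
\Pr[|z|>s^2]=e^{-\Omega(s^2)},\qquad
\E\,e^{i\omega z}=\frac{\sum_{k\in\Z}e^{-s^2(\omega+2\pi k)^2/2}}{\sum_{k\in\Z}e^{-s^2(2\pi k)^2/2}}=e^{-s^2\omega^2/2}\pm e^{-\Omega(s^2)}
\end{equation}
for $|\omega|\le\pi$, where the middle expression is Poisson summation. The next lemma plays the role of the cell lemma of \cite{GLWYZ25}. It is a form of the convolution theorems of \cite{Reg09,Pei10}.

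\begin{lemma}[Simulating a continuous Gaussian]\label{lem:simulate}
Let $V\in\R^{n\times m}$ and $s\ge1$ satisfy $s^2VV^\top\preceq\Sigma/2$. Let $z\sim\calD_s^{\otimes m}$ and $h\sim\calN(0,\Sigma-s^2VV^\top)$ be independent. Then $\TVD(Vz+h,\calN(0,\Sigma))=O(me^{-\pi^2s^2})$.
\end{lemma}
\begin{proof}
We may assume that $me^{-\pi^2s^2}$ is below a small constant. If $z$ were drawn from $\calN(0,s^2I)$, then $y=Vz+h$ would have law $\calN(0,\Sigma)$. Given $y$, the vector $z$ would be Gaussian with some mean $c(y)$ and covariance $\Gamma=s^2I-s^4V^\top\Sigma^{-1}V\succeq s^2I/2$. Writing the joint density in two ways,
\[\varphi_{s^2I}(z)\,\varphi_{\Sigma-s^2VV^\top}(y-Vz)=\varphi_\Sigma(y)\,\varphi_\Gamma(z-c(y)).\]
For discrete $z$, the density of $Vz+h$ is therefore
\[\varphi_\Sigma(y)\cdot\frac{\sum_{z\in\Z^m}\varphi_\Gamma(z-c(y))}{\sum_{z\in\Z^m}\varphi_{s^2I}(z)}.\]
By Poisson summation, each sum differs from $1$ by at most $\sum_{k\in\Z^m\setminus\{0\}}e^{-\pi^2s^2|k|^2}=O(me^{-\pi^2s^2})$.
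\end{proof}

\subsection{Quantum Protocols and Information Cost}
Alice and Bob have classical inputs $x,y$ and share a finite-dimensional pure state $\psi$ that does not depend on the inputs. They apply isometries controlled by their inputs and exchange messages whose sizes are fixed in advance. At the end Bob measures and accepts or rejects. Local channels and shared randomness fit this model after purification. The following factorization is standard \cite{Kre95,Raz03,LS09}.

\begin{lemma}\label{lem:factor}
If a protocol communicates $K$ qubits, then its acceptance probability equals $\langle a_x,b_y\rangle$ for some vectors with $|a_x|,|b_y|\le2^K$.
\end{lemma}
\begin{proof}
Expand each message in the computational basis. The final state is $\sum_{\tau\in\{0,1\}^K}(A_\tau\otimes B_\tau)\psi$, with contractions $A_\tau$ depending on $x$ and $B_\tau$ depending on $y$. Let $\Pi$ be Bob's accepting projection. Take $a_x=\bigoplus_{\tau,\tau'}(A_{\tau'}^\dagger A_\tau\otimes I)\psi$ and $b_y=\bigoplus_{\tau,\tau'}(I\otimes B_\tau^\dagger\Pi B_{\tau'})\psi$.
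\end{proof}

Let the inputs have law $\mu$, purified by a reference register $R$ as $|\mu\rangle=\sum_{x,y}\sqrt{\mu(x,y)}\,|x\rangle|y\rangle|x,y\rangle_R$. While a message $M$ is in transit, let $A$ and $B$ denote everything held by Alice and by Bob. The state of $ABMR$ is pure. The \emph{quantum information cost} \cite{Tou15} of a protocol $\mathcal P$ is
\begin{equation}\label{eq:qic}
\QIC(\mathcal P,\mu)=\frac12\sum_MI(M;R\mid B)=\frac12\sum_M\big(H(M\mid A)+H(M\mid B)\big).
\end{equation}
The second equality uses purity, and shows that $A$ and $B$ play symmetric roles. Recall that $0\le\frac12I(M;R\mid B)\le\min\{\log\dim M,\log\dim R\}$.

\begin{theorem}[State redistribution \cite{DY08,YD09}]\label{thm:redist}
Fix a finite-dimensional pure state on $ABMR$. Given $N$ copies, with Alice holding $A^NM^N$ and Bob holding $B^N$, there is an entanglement-assisted protocol that transfers $M^N$ to Bob using $N(\frac12I(M;R\mid B)+o(1))$ qubits. The resulting state on $A^NB^NM^NR^N$ has trace distance $o(1)$ from the original as $N\to\infty$.
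\end{theorem}

As in \cite{Tou15}, we can apply this theorem to each message in turn and add up the errors. So $N$ parallel runs of a fixed protocol $\mathcal P$ on inputs from $\mu^{\otimes N}$ can be simulated with
\begin{equation}\label{eq:compress}
N\big(\QIC(\mathcal P,\mu)+o(1)\big)
\end{equation}
qubits, changing the joint law of inputs and outputs by $o(1)$. The players may set aside classical copies of their inputs beforehand, since these can be regarded as part of the reference.

\section{Lifting Framework}
We first prove a communication bound for detecting one planted coordinate, and then deduce the lifting theorem. For a distribution $\nu$ on $\Z_Q$, let $\widehat\nu(\omega)=\E_{z\sim\nu}e^{i\omega z}$, where $\omega$ ranges over the multiples of $2\pi/Q$ in $(-\pi,\pi]$.

\begin{definition}[Smooth pair]
Let $0<\rho\le1$. Two distributions $\nu_0,\nu_1$ on $\Z_Q$ with disjoint supports form a \emph{$\rho$-smooth pair} if for every $\omega$,
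\[|\widehat\nu_0(\omega)|+\rho\,|\widehat\nu_1(\omega)-\widehat\nu_0(\omega)|\le1.\]
\end{definition}

Fix such a pair and put $\nu_w=(1-w)\nu_0+w\nu_1$. For $w\in[0,1]$, let $\mu_w$ be the law of $(x,x+z)$, where $x$ is uniform in $\Z_Q$ and $z\sim\nu_w$ is independent of $x$. A coordinate $(x,y)$ is \emph{null} if $y-x\in\supp\nu_0$, and \emph{planted} if $y-x\in\supp\nu_1$.

\subsection{Finding Many Planted Coordinates}
\begin{lemma}\label{lem:many}
Consider a protocol on inputs $x,y\in\Z_Q^N$ that communicates $K$ qubits, in any number of messages. Suppose it never accepts an input with fewer than $k$ planted coordinates, and that for some $0<w\le\rho/4$ it accepts with probability at least $1/4$ under $\mu_w^{\otimes N}$. Then
\[K\ge\frac{k-1}{4}\sqrt{\frac\rho w}.\]
\end{lemma}
\begin{proof}
With the vectors of Lemma~\ref{lem:factor}, define the polynomial
\[F(\zeta)=Q^{-N}\sum_{x,y\in\Z_Q^N}\nu_\zeta^{\otimes N}(y-x)\,\langle a_x,b_y\rangle,\qquad\zeta\in\mathbb C.\]
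It has three properties.
\begin{enumerate}
\item For $\zeta\in[0,1]$, it is the acceptance probability under $\mu_\zeta^{\otimes N}$, so $|F(\zeta)|\le1$.
\item For $|\zeta|\le\rho$, we have $|F(\zeta)|\le4^K$. Indeed, smoothness gives $|\widehat\nu_\zeta(\omega)|\le1$ for all $\omega$. Hence convolution with $\nu_\zeta^{\otimes N}$ is a contraction on $L_2(\Z_Q^N)$, also for vector-valued functions. By Cauchy--Schwarz, $|F(\zeta)|\le(\E_x|a_x|^2)^{1/2}(\E_y|b_y|^2)^{1/2}\le4^K$.
\item $F$ is divisible by $\zeta^k$. Indeed, $F(\zeta)=\sum_{I\subseteq[N]}\zeta^{|I|}(1-\zeta)^{N-|I|}F_I$, where $F_I$ is the acceptance probability when the coordinates in $I$ have law $\mu_1$ and the others have law $\mu_0$. The supports are disjoint, so $F_I=0$ whenever $|I|<k$.
\end{enumerate}

The function $G(u)=F(\rho u^2)$ is bounded by $4^K$ on the closed unit disc and by $1$ on $[-1,1]$. On the upper half-disc, $\eta(u)=\frac2\pi\arg\frac{1+u}{1-u}$ is bounded and harmonic. It equals $0$ on the diameter and $1$ on the arc. Since $\log|G|$ is subharmonic, the two-constants theorem gives $|G(u)|\le4^{K\eta(u)}$. Moreover $|\arg(1\pm u)|\le\arcsin|u|\le\frac\pi2|u|$, so $\eta(u)\le2|u|$. The lower half-disc is symmetric. Therefore
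\[|F(\zeta)|\le4^{2K\sqrt{|\zeta|/\rho}}\qquad\text{for }|\zeta|\le\rho.\]
Now apply the maximum principle to $F(\zeta)/\zeta^k$ on the disc of radius $4w$. We get
\[\tfrac14\le F(w)\le4^{-k}\cdot4^{4K\sqrt{w/\rho}},\]
which rearranges to the claim.
\end{proof}

\subsection{Detecting One Planted Coordinate}
\begin{definition}[Detector]
Consider a protocol on inputs $x,y\in\Z_Q^m$. For $j\in[m]$ and $z\in\Z_Q$, let $p_j(z)$ be its acceptance probability when $x_j$ is uniform, $y_j=x_j+z$, and the other coordinates are drawn independently from $\mu_0$. The protocol is a \emph{detector} if for every $j$ we have $p_j(z)\le0.4$ on $\supp\nu_0$ and $p_j(z)\ge0.5$ on $\supp\nu_1$.
\end{definition}

The next lemma combines the direct sum, subadditivity and continuity properties of information cost from \cite{Tou15,BGKMT18}. We prove the versions that we need.

\begin{lemma}\label{lem:single}
Suppose there is a detector on $m$ coordinates with $r$ messages and $C$ qubits. For every $0<w\le1/4$, there is a protocol $\mathcal P$ on one coordinate that accepts each null input with probability at most $w$, accepts each planted input with probability at least $1-w$, and satisfies
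\[\QIC(\mathcal P,\mu_w)\le O\Big(\frac Cm\log\frac1w\Big)+2rw\log Q+rH_2(w).\]
\end{lemma}
\begin{proof}
\emph{Direct sum.} Define $\mathcal P_j$ as follows. The players place their input in coordinate $j$. For each $i\ne j$, they share the state $|\mu_0\rangle$ in advance and use it as coordinate $i$. Its reference $R_i$ is held by Bob if $i<j$ and by Alice if $i>j$. They then run the detector without touching these references.

On inputs from $\mu_0$, the global state of $\mathcal P_j$ is that of the detector on $\mu_0^{\otimes m}$. Let $B$ denote Bob's registers in the detector. By the chain rule,
\[\sum_{j=1}^m\QIC(\mathcal P_j,\mu_0)=\frac12\sum_M\sum_{j=1}^mI(M;R_j\mid BR_{<j})=\frac12\sum_MI(M;R_1\cdots R_m\mid B)\le C.\]
Fix $j$ with $\QIC(\mathcal P_j,\mu_0)\le C/m$.

\emph{Amplification.} On input $(x,y)$, the protocol $\mathcal P$ runs $D=O(\log(1/w))$ copies of $\mathcal P_j$ in parallel. Copy $d$ receives $(x+u_d,y+u_d)$, where the $u_d\in\Z_Q$ are independent shared uniform shifts. The copies accept independently, each with probability $p_j(y-x)$. Bob accepts if at least $0.45D$ of them do, and Hoeffding's inequality gives the error bounds.

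The protocol $\mathcal P$ has $r$ messages. By strong subadditivity, $H(M_1\cdots M_D\mid A)\le\sum_dH(M_d\mid A_d)$, where $A_d$ is Alice's part of copy $d$. The same holds for Bob. Under $\mu_0$, the reduced state of each copy is that of $\mathcal P_j$ under $\mu_0$. So \eqref{eq:qic} gives $\QIC(\mathcal P,\mu_0)\le DC/m$.

\emph{Continuity.} The state of $ABM$ under $\mu_w$ is the mixture of its states under $\mu_0$ and $\mu_1$, with weights $1-w$ and $w$. The entropy of such a mixture is at least the average entropy, and exceeds it by at most $H_2(w)$. Hence each conditional entropy in \eqref{eq:qic} exceeds its average by at most $H_2(w)$, and
\[\QIC(\mathcal P,\mu_w)\le(1-w)\QIC(\mathcal P,\mu_0)+w\,\QIC(\mathcal P,\mu_1)+rH_2(w).\]
Finally, $\QIC(\mathcal P,\mu_1)\le2r\log Q$, because the reference has dimension $Q^2$.
\end{proof}

\begin{theorem}\label{thm:detect}
A detector for a $\rho$-smooth pair on $m$ coordinates, with $r$ messages, communicates
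\[C=\Omega\Big(\frac{\rho\,m}{rL^2}\Big)\ \text{ qubits},\qquad\text{where }L=\log(2rQ/\rho).\]
\end{theorem}
\begin{proof}
Let $w=\rho/(crL)^2$ for a large absolute constant $c$, and take $\mathcal P$ from Lemma~\ref{lem:single}. We build a protocol on $N$ coordinates, and let $N\to\infty$ with all other parameters fixed.
\begin{enumerate}
\item The players set aside copies of their inputs, and run the compressed simulation \eqref{eq:compress} of $N$ copies of $\mathcal P$ for the law $\mu_w$.
\item Bob sends the set of coordinates on which $\mathcal P$ accepted, keeping only the first $\lfloor3wN\rfloor$ if there are more. Alice replies with her saved inputs on this set.
\item Bob accepts if at least $k=\lceil wN/2\rceil$ coordinates in the set are planted.
\end{enumerate}
Step 3 is an exact check, so the protocol never accepts an input with fewer than $k$ planted coordinates.

Under $\mu_w$, a run of $\mathcal P$ accepts with probability at most $2w$. With probability at least $w(1-w)$, its input is planted and it accepts. By the law of large numbers, the protocol accepts with probability $1-o(1)$ under $\mu_w^{\otimes N}$. Lemma~\ref{lem:many} shows that it communicates at least $N\sqrt{\rho w}/8-o(N)$ qubits.

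Step 2 costs at most $NH_2(3w)+1+3wN\lceil\log Q\rceil$ bits. Adding the cost of step 1, dividing by $N$, and taking the limit,
\[\frac{\sqrt{\rho w}}8\le O\Big(\frac Cm\log\frac1w\Big)+O\Big(rw\log\frac Qw\Big).\]
We have $\log(Q/w)=O(L+\log c)$ and $rw=\sqrt{\rho w}/(cL)$. So the last term is at most $\sqrt{\rho w}/16$ when $c$ is large enough. Since $\sqrt{\rho w}=\rho/(crL)$ and $\log(1/w)=O(L)$, the theorem follows.
\end{proof}

\subsection{Putting It All Together}
\begin{theorem}[Quantum lifting]\label{thm:lifting}
Let $W\ge n\ge2$, where $W$ is an integer larger than an absolute constant. Let $g\sim\calN(0,\Sigma)$ with $W^{12}I\preceq\Sigma\preceq W^{20}I$. Let $f:\Z^n\to\{0,1,\bot\}$, and let $\Theta$ be a finite nonempty set of vectors with $|\theta|_\Sigma\le W$. Suppose that:
\begin{enumerate}
\item $\Pr[f(\rnd g)=0]\ge0.99$.
\item $\Pr[f(\rnd{g+a\theta})=1]\ge0.99$ for all $\theta\in\Theta$ and $a\in\{-1,1\}$.
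\item A $P$-pass algorithm with $S$ qubits computes $f(x)$, whenever $f(x)\ne\bot$, on streams of length at most $W^{25}$.
\end{enumerate}
Then there is a random real matrix $A$ with $O(P^2S\log^2W)$ rows such that for every $\theta\in\Theta$,
\[\Pr_A\big[\TVD(Ag,A(g+\theta))\ge1/3\big]\ge0.9.\]
\end{theorem}
\begin{proof}
Let $\Theta^+=\{\theta+u:\theta\in\Theta,\ |u|_\Sigma\le1\}$, a compact set. By Fact~\ref{fact:shift},
\begin{equation}\label{eq:robust}
\Pr[f(\rnd{g\pm\theta})=1]\ge0.6\qquad\text{for all }\theta\in\Theta^+.
\end{equation}
Together with the first assumption, this forces $|\theta|_\Sigma\ge1$ on $\Theta^+$. Write $\tilde\theta=\Sigma^{-1/2}\theta$. By the minimax theorem, we can define $\kappa$ by
\begin{equation}\label{eq:minimax}
\frac1\kappa=\min_{\mathcal Q}\ \lambda_{\max}\big(\E_{\theta\sim\mathcal Q}\,\tilde\theta\tilde\theta^\top\big)=\max_{J\succeq0,\ \tr J=1}\ \min_{\theta\in\Theta^+}\tilde\theta^\top J\tilde\theta,
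\end{equation}
where $\mathcal Q$ ranges over distributions on $\Theta^+$. Taking traces shows that $\kappa\le n$.

Steps 1--3 use the first expression to prove $\kappa=O(P^2S\log^2W)$. For this we may assume $\kappa\ge1$ and $P\le n$. Step 4 uses the second expression to build a sketch with $O(1+\kappa)$ rows.

\paragraph{Step 1: splitting the Gaussian.}
Set $s=W$, $t=W^3$, $T=st$ and $Q=W^{10}$. By Carath\'eodory's theorem, some optimal $\mathcal Q$ is supported on at most $n^2$ points. Form a list $\theta_1,\dots,\theta_m$ in which each such point $\theta$ appears $\lfloor\mathcal Q(\theta)\kappa t^2/8\rfloor$ times. Then
\[\kappa t^2/16\le m\le W^7,\qquad t^{-2}\sum_j\theta_j\theta_j^\top\preceq\Sigma/8.\]
Let $V$ be the integer matrix with columns $v_j=\rnd{\theta_j/T}$. Since $\Sigma\succeq W^{12}I$,
\begin{equation}\label{eq:columns}
|Tv_j-\theta_j|_\Sigma\le1/W,\qquad|v_j|_\Sigma\le2/W^3.
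\end{equation}
The operator norm of $s\Sigma^{-1/2}V$ is at most $1/\sqrt8+s\sqrt{mn}/W^6\le1/\sqrt2$. Thus $s^2VV^\top\preceq\Sigma/2$.

\paragraph{Step 2: a smooth pair.}
Let $\nu_0$ be $\calD_s$ conditioned on $|z|\le W^2$. Let $\nu_1$ be the law of $z\pm T$, with $z\sim\nu_0$ and an independent uniform sign. We regard both as distributions on $\Z_Q$, where their supports are disjoint. We claim that they are $\rho$-smooth for $\rho=1/(2t^2)$.

The condition holds with equality at $\omega=0$. For $\omega\ne0$, put $u=s^2\omega^2/2\ge W^{-18}$. We have $\widehat\nu_1(\omega)=\widehat\nu_0(\omega)\cos T\omega$ and $1-\cos T\omega\le\min\{2,t^2u\}$. By \eqref{eq:dg},
\[|\widehat\nu_0(\omega)|\big(1+\rho(1-\cos T\omega)\big)\le e^{-u}(1+u/2)+e^{-\Omega(W^2)}\le e^{-u/2}+e^{-\Omega(W^2)}\le1.\]

\paragraph{Step 3: the algorithm gives a detector.}
Run $O(1)$ copies of the algorithm in parallel to reduce its error to $0.01$. Identify $\Z_Q$ with $\{0,\dots,Q-1\}$. Bob privately samples $h\sim\calN(0,\Sigma-s^2VV^\top)$. Alice's half of the stream adds $-Vx$, and Bob's half adds $Vy+\rnd h$. If $\|h\|_1>W^{12}$, which has probability at most $1/W$, Bob uses $h=0$ instead.

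By \eqref{eq:columns} and $\Sigma\preceq W^{20}I$, each half needs $O(mQ\sqrt n\,W^7)=O(W^{24.5})$ updates. Pad each half to length $\lfloor W^{25}/2\rfloor$ with zero updates. Passing the memory back and forth gives a protocol with $2P-1$ messages and $O(PS)$ qubits. It accepts when the algorithm outputs $1$.

Fix $j$ and a difference $aT+z'$ for coordinate $j$, where $a\in\{-1,0,1\}$ and $|z'|\le W^2$. Draw $z\sim\nu_0^{\otimes m}$, and use $z_i$ as the difference in each coordinate $i\ne j$. Since $x$ is uniform, some coordinate wraps around modulo $Q$ with probability at most $(mW^2+T)/Q=O(1/W)$. Apart from this event and the event $\|h\|_1>W^{12}$, the final vector of the stream is the rounding of
\[(Vz+h)+a\theta_j+e,\qquad e=a(Tv_j-\theta_j)+(z'-z_j)v_j.\]
By \eqref{eq:columns}, $|e|_\Sigma\le5/W$. The vector $h$ is independent of $z$ and has covariance at least $\Sigma/2$. So by Fact~\ref{fact:shift}, dropping $e$ changes the law by $O(1/W)$. By \eqref{eq:dg} and Lemma~\ref{lem:simulate}, the law of $Vz+h$ is within $O(1/W)$ of that of $g$.

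The final vector is therefore within $O(1/W)$ of $\rnd{g+a\theta_j}$ in total variation. If $a=0$, the protocol accepts with probability at most $0.02+O(1/W)\le0.4$. If $a=\pm1$, then by \eqref{eq:robust} it accepts with probability at least $0.59-O(1/W)\ge0.5$. So it is a detector. Since $\rho m\ge\kappa/32$ and $L=O(\log W)$, Theorem~\ref{thm:detect} gives
\[PS=\Omega\Big(\frac{\kappa}{P\log^2W}\Big).\]

\paragraph{Step 4: the sketch.}
Change coordinates by $\Sigma^{-1/2}$, so that $g$ is standard and $\tilde\theta=\theta$. Let $\Pi$ be the orthogonal projection onto the row space of the sketch. By Fact~\ref{fact:shift}, it suffices to ensure that $|\Pi\theta|\ge1$ with probability at least $0.9$.

By \eqref{eq:minimax}, there is $J\succeq0$ with $\tr J=\kappa$ and $\theta^\top J\theta\ge1$ on $\Theta^+$. Put $\lambda=1/240$. Let $U$ be the span of the eigenvectors of $J$ with eigenvalue above $\lambda$, so that $\dim U\le\kappa/\lambda$. Let $J'$ be $J$ with those eigenvalues set to zero. The sketch consists of a basis of $U$ together with a matrix $G$ of $k=\lceil\max\{\kappa,1\}/\lambda\rceil$ independent rows from $\calN(0,J')$.

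Fix $\theta\in\Theta$. If $|\Pi_U\theta|\ge1$, we are done. Otherwise $\theta-\Pi_U\theta\in\Theta^+$, and so $q=\theta^\top J'\theta\ge1$. The vector $v=G^\top G\theta$ lies in the row space. The inner product $\langle v,\theta\rangle=|G\theta|^2$ is $q$ times a $\chi^2_k$ variable. By Chebyshev's inequality, it is at least $kq/2$ with probability at least $0.95$. Also,
\[\E|v|^2=kq\tr J'+k(k+1)|J'\theta|^2\le3\lambda k^2q,\]
so $|v|^2\le60\lambda k^2q$ with probability at least $0.95$. When both events hold,
\[|\Pi\theta|^2\ge\frac{\langle v,\theta\rangle^2}{|v|^2}\ge\frac{q}{240\lambda}\ge1.\qedhere\]
\end{proof}

\section{Bounded-Round Quantum Communication}
\subsection{The Gap $L_\infty$ Problem}
\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $Q=4t$. Let $\nu_0$ give probabilities $\frac14,\frac12,\frac14$ to $-1,0,1$, and let $\nu_1$ be the point mass at $2t$. Then $\widehat\nu_0\ge0$, and
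\[1-\widehat\nu_0(\omega)=\sin^2(\omega/2),\qquad1-\widehat\nu_1(\omega)=2\sin^2(t\omega)\le8t^2\sin^2(\omega/2).\]
Hence the pair is $1/(8t^2)$-smooth.

Let $d$ be the distance on the cycle $\Z_Q$. Encode $x\in\Z_Q$ as $(d(x,0),d(x,t))\in\{0,\dots,2t\}^2$. The encodings of a null pair differ by at most $1$ in each entry. The encodings of $x$ and $x+2t$ differ by $2|t-d(x,0)|$ and $2|t-d(x,t)|$. These two numbers sum to $2t$, so one of them is at least $t$. A protocol for $\Gap(n,t)$ is therefore a detector on $\lfloor n/2\rfloor$ coordinates, and Theorem~\ref{thm:detect} gives the lower bound.

The upper bound combines standard tools. Split the coordinates into $b=O(1+n\log n/t^2)$ blocks of size at most $\max\{1,t^2/(c\log n)\}$, for a large constant $c$. Using shared random signs, each player computes the signed sum of each block, a number of $O(\log n)$ bits. If $\|x-y\|_\infty\le1$, then with high probability the two sums differ by less than $t$ in every block. If a coordinate differs by at least $t$, then by symmetry so do the sums of its block with probability at least $1/2$. The players search for such a block by running $\lceil b/r^2\rceil$ distributed Grover searches \cite{BCW98} in parallel, each on at most $r^2$ blocks, and verifying the results. This takes $O(r)$ messages and $O((r+b/r)\log n)$ qubits. A constant number of parallel repetitions brings the error below $1/3$.
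\end{proof}

\subsection{Why Multiparty Disjointness Does Not Suffice}
The usual insertion-only reduction for $F_p$ has $t=\Theta(n^{1/p})$ players. They hold sets $X_1,\dots,X_t\subseteq[n]$ of size $O(n/t)$. The sets are pairwise disjoint, except possibly for one element that belongs to all of them. The task is to decide whether such an element exists.

\begin{proposition}\label{prop:disj}
This problem has a one-way quantum protocol with error at most $1/10$ in which every message has $O((n/t^3+\log t)\log n)$ qubits.
\end{proposition}
\begin{proof}
First use one qubit per element, initially $|0\rangle$. Player $j<t$ resets each qubit outside $X_j$ to $|0\rangle$, and rotates each qubit in $X_j$ by the angle $\pi/(2t-2)$. Player $t$ measures and accepts if some qubit in $X_t$ is $1$. A common element is never reset and ends in state $|1\rangle$. Every other element of $X_t$ was reset by player $t-1$. So this protocol makes no error.

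Each message is a pure product state. Apart from a common element, only $O(n/t)$ qubits differ from $|0\rangle$, and each of those has been rotated once. The expected Hamming weight is thus at most $1+O(n/t^3)$. By a Chernoff bound, the weight exceeds some $k=O(n/t^3+\log t)$ with probability at most $1/(400t^2)$. Each player compresses the message into the span of strings of weight at most $k$. This takes $O(k\log n)$ qubits and changes the state by at most $1/(10t)$ in trace distance.
\end{proof}

\section{Applications to Streaming Lower Bounds}\label{sec:apps}
\subsection{General Norms}
The \emph{Gaussian cotype-$2$ constant} $C_2$ of a norm is the least number such that
\[\sum_j\|x_j\|^2\le C_2^2\ \E\Big\|\sum_j\gamma_jx_j\Big\|^2\]
for all finite families of vectors $x_j$, where the $\gamma_j$ are independent standard Gaussians. For links between cotype and classical sketching, see \cite{AKR18}.

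\begin{lemma}\label{lem:cotype}
Suppose $|x|\le\|x\|\le\beta|x|$ on $\R^n$, where $\beta=\poly(n)$. A $P$-pass quantum algorithm that $\alpha$-approximates $\|x\|$ on streams of length $\poly(n)$ uses $\Omega\big(C_2^2/(\alpha^2P^2\log^2n)\big)$ qubits.
\end{lemma}
\begin{proof}
We may assume $\alpha\le C_2$, and we have $C_2\le\beta$. Choose nonzero vectors $x_j$ with $\E\|\sum_j\gamma_jx_j\|^2=1$ and $\sum_j\|x_j\|^2\ge C_2^2/2$. Note that $\sum_j|x_j|^2\le1$. Let $W=\poly(n)$ be a large integer with $W\ge500\alpha\beta n$, and set
\[\sigma=W^7,\qquad\Sigma=\sigma^2\Big(\sum_jx_jx_j^\top+\frac{I}{\beta^2n}\Big),\qquad\theta_j=500\alpha\sigma\,\frac{x_j}{\|x_j\|}.\]
Then $W^{12}I\preceq\Sigma\preceq W^{20}I$ and $|\theta_j|_\Sigma\le W$.

For $g\sim\calN(0,\Sigma)$ we have $\E\|g\|\le2\sigma$, so $\|g\|\le200\sigma$ with probability at least $0.99$. Rounding changes the norm by at most $\beta\sqrt n\le\sigma$. Define $f(x)=0$ if $\|x\|\le201\sigma$, define $f(x)=1$ if $\|x\|>201\alpha\sigma$, and set $f(x)=\bot$ otherwise. An $\alpha$-approximation determines $f$, and all assumptions of Theorem~\ref{thm:lifting} hold. We obtain a random sketch with $k=O(P^2S\log^2n)$ rows.

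It remains to prove the real-valued lower bound. Draw $\theta=\theta_j$ with probability proportional to $\|x_j\|^2$. Then $\E\,\theta\theta^\top\preceq O(\alpha^2/C_2^2)\,\Sigma$. Fix a matrix $A$ with $k$ rows, and let $\Pi$ project onto the row space of $A\Sigma^{1/2}$. By Fact~\ref{fact:shift},
\[\E_\theta\,\TVD\big(Ag,A(g+\theta)\big)^2\le\E_\theta|\Pi\Sigma^{-1/2}\theta|^2=O(k\alpha^2/C_2^2).\]
For the lifted sketch, the left side is at least $0.1$ on average over $A$. Hence $k=\Omega(C_2^2/\alpha^2)$.
\end{proof}

\subsection{$L_p$, Symmetric, and Cascaded Norms}
For a symmetric norm and $k\le n$, let $b_k$ and $M_k$ be its maximum and its median on the Euclidean unit sphere of the first $k$ coordinates. The \emph{maximum modulus of concentration} is $\mmc=\max_kb_k/M_k$ \cite{BBCKY17}.

\begin{proof}[Proof of Theorem~\ref{thm:apps}]
Item 4 is Lemma~\ref{lem:cotype}, after rescaling the norm. The other norms are within a factor $\poly(n)$ of the Euclidean norm, so it suffices to bound their cotype constants from below.

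\emph{$L_p$ norms.} Take $x_j=e_j$. Then $\sum_j\|x_j\|_p^2=n$, while $\E\|\gamma\|_p^2\le(n\,\E|\gamma_1|^p)^{2/p}=O(n^{2/p})$. So $C_2^2=\Omega(n^{1-2/p})$.

\emph{Symmetric norms.} Take a Euclidean unit vector in $\R^k$ of norm $b_k$. Let the $x_j$ be its images under all signed permutations of $\R^k$, scaled by a common factor so that $\sum_jx_jx_j^\top=I_k$. Then $\sum_j\|x_j\|^2=kb_k^2$, and $\sum_j\gamma_jx_j$ is a standard Gaussian in $\R^k$. The root mean square of a norm on the sphere is at most an absolute constant times its median \cite{MS86}. Hence $\E\|\sum_j\gamma_jx_j\|^2=O(kM_k^2)$, and $C_2=\Omega(b_k/M_k)$ for every $k$.

\emph{Cascaded norms.} Let the $x_j$ be the $ab$ matrices with a single entry equal to $1$. Each has norm $1$, and a standard Gaussian matrix has expected squared norm $O(a^{2/p}b^{2/q})$. So $C_2^2=\Omega(a^{1-2/p}b^{1-2/q})$.
\end{proof}

For $L_p$ norms the bound already holds on short streams. Let $t=\lceil2\alpha n^{1/p}\rceil$. An $\alpha$-approximation to $\|x-y\|_p$ solves $\Gap(n,t)$, so Theorem~\ref{thm:gap} gives item 1 for streams of length $O(\alpha n^{1+1/p})$.

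\end{document}
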